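\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Gr{{\rm Gr}}
\def\Fl{{\rm Fl}}
\def\Mat{{\rm Mat}}
\def\bl{{\boldsymbol\lambda}}
\DeclareMathOperator{\cork}{corank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Stanley symmetric functions and saturation]{Stanley symmetric functions, Kostant--Kumar modules and saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

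\begin{abstract}
We extend the saturation theorem of Knutson and Tao to the $GL(n)$-modules attached to trees of flags. It follows that the Schur support of every Stanley symmetric function is convex, and that the refined Littlewood--Richardson coefficients of Kushwaha, Raghavan and Viswanath are saturated for every permutation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Write $V_\lambda$ for the irreducible representation of $GL(n,\C)$ with highest weight $\lambda$, and $c_{\lambda\mu}^\nu$ for the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$. By the work of Klyachko \cite{Kly} and of Knutson and Tao \cite{KT}, the triples with $c_{\lambda\mu}^\nu\neq0$ are exactly the lattice points of a rational polyhedral cone. In particular these coefficients are {\it saturated}: if $c_{m\lambda,m\mu}^{m\nu}\neq 0$ for some $m\geq1$, then $c_{\lambda\mu}^\nu\neq0$. We consider the corresponding question for two larger families of coefficients.

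The first family comes from the {\it Stanley symmetric function} $F_w$ of a permutation $w\in S_n$ \cite{Sta}. Edelman and Greene \cite{EG} showed that the coefficients in
$$
F_w=\sum_\nu a_{w,\nu}\,s_\nu
$$
are nonnegative. The partitions with $a_{w,\nu}\neq0$ have at most $n$ parts, and they form the {\it Schur support} of $F_w$. Stanley found the least and the greatest of them in dominance order. When $w$ avoids $321$, the function $F_w$ is a skew Schur function \cite{BJS}, so its Schur support is the set of lattice points of a polytope by \cite{KT}. For general $w$, Monical, Tokcan and Yong \cite{MTY} proved such a statement for the monomials of $F_w$. The set of monomials, however, depends only on the greatest partition of the Schur support.

The second family comes from the {\it Kostant--Kumar module} $K(\lambda,w,\mu)$, used by Kumar \cite{Kum} to prove the Parthasarathy--Ranga Rao--Varadarajan conjecture. It is the submodule of $V_\lambda\otimes V_\mu$ generated by the product $v_\lambda\otimes v_{w\mu}$ of two extremal weight vectors. The multiplicity $c_{\lambda\mu}^\nu(w)$ of $V_\nu$ in this module is the {\it refined Littlewood--Richardson coefficient}, and it equals $c_{\lambda\mu}^\nu$ when $w$ is the longest permutation $w_0$. Kushwaha, Raghavan and Viswanath \cite{KRV} posed the saturation problem for these numbers. Using hives, they solved it when $w$ avoids $312$, avoids $231$, or is a commuting product of such permutations. A version for flagged skew shapes is proved in \cite{KRSV}.

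We answer both questions with no hypothesis on $w$. As far as we know, neither part of the following theorem was known in general.

\begin{theorem}\label{thm:intro}
Let $w\in S_n$.
\begin{enumerate}
\item Every lattice point in the convex hull in $\R^n$ of the Schur support of $F_w$ belongs to the Schur support.
\item The triples $(\lambda,\mu,\nu)$ with $c_{\lambda\mu}^\nu(w)\neq0$ are the lattice points of a rational polyhedral cone. In particular, for every $m\geq1$,
$$
c_{m\lambda,m\mu}^{m\nu}(w)\neq0\iff c_{\lambda\mu}^\nu(w)\neq0.
$$
\end{enumerate}
\end{theorem}

Both parts are cases of Theorem \ref{thm:main}, which concerns families of flags indexed by the vertices of a tree. That theorem also gives saturation for the Schur modules of all strongly separated diagrams, and for the symmetrized characters of all generalized Demazure modules in type $A$.

The main step, Theorem \ref{thm:rank}, is a min-max formula for the rank of a generic projection $V\otimes\C^N\to V\otimes\C^q$ on a direct sum of subspaces taken from the flags. Its proof passes to a quotient determined by an element of the kernel. This kind of induction is due to Schofield \cite{Sch} for general representations of quivers (see also \cite{CB}), and it underlies the proofs of the saturation theorem by Derksen and Weyman \cite{DW} and by Belkale \cite{Bel}. Those proofs treat mutually generic flags, whereas our flags are in special position. What we add is the observation that, along a tree, the flags induced on a quotient $V/I$ can still be moved freely while all intersections with $I$ stay fixed. Section \ref{sec:other} shows that convexity fails for the classes of arbitrary subvarieties of the Grassmannian, and poses two problems.

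\section{Trees of flags and their quotients}\label{sec:trees}
We work over $\C$, with the Zariski topology. Let $V$ be a vector space of dimension $n\geq 0$, and let $\Fl(V)$ be the variety of complete flags $0=F_0\subset F_1\subset\cdots\subset F_n=V$.

A {\it labeled tree} $\Gamma$ is a finite tree in which each edge carries a label, which is either $0$ or an integer $i$ with $1\leq i\leq n-1$. Let $Z_\Gamma(V)$ be the variety of tuples $F=(F^x)$ of complete flags, one for each vertex $x$, such that
$$
F^x_d=F^y_d\quad\text{for all }d\neq i,\qquad\text{whenever $xy$ is an edge with label $i$.}
$$
Thus the label $0$ forces $F^x=F^y$. Attaching a leaf to $\Gamma$ either leaves $Z_\Gamma(V)$ unchanged or replaces it by a $\mathbb P^1$-bundle over it. So $Z_\Gamma(V)$ is irreducible and projective, and its dimension is $\dim\Fl(V)$ plus the number of nonzero labels. If $\Gamma$ is a path and we fix the flag at one end, we obtain a Bott--Samelson variety, in the form used by Magyar \cite{Mag}.

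Let $F\in Z_\Gamma(V)$ and let $I\subseteq V$ be a subspace. The {\it type} of $(F,I)$ is the function
$$
\tau(x,d)=\dim(F^x_d\cap I).
$$
There are finitely many types. For each $x$, the spaces $(F^x_d+I)/I$ form a complete flag of $V/I$ once repetitions are removed. We write $F/I$ for the tuple of these flags. Note that the image of $F^x_d$ has dimension $d-\tau(x,d)$.

We define a labeled tree $\Gamma/\tau$ with the same vertices and edges as $\Gamma$. If an edge $xy$ has label $i\geq1$ and $\tau(x,i-1)=\tau(x,i+1)$, its new label is $i-\tau(x,i)$, which equals $i-\tau(y,i)$. Every other edge gets the label $0$.

The case analysis in the next proof is the one behind Deodhar's decomposition \cite{Deo}.

\begin{lemma}\label{lem:lift}
Let $(F,I)$ have type $\tau$, and put
$$
Y=\{G\in Z_\Gamma(V)\mid G^x_d\cap I=F^x_d\cap I\text{ for all $x$ and $d$}\}.
$$
Then $Y$ is irreducible, and $G\mapsto G/I$ is a surjective morphism from $Y$ to $Z_{\Gamma/\tau}(V/I)$.
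\end{lemma}
\begin{proof}
The set $Y$ is locally closed. Each $G^x_d+I$ has constant dimension on $Y$, so $G\mapsto G/I$ is a morphism to a product of flag varieties. We use induction on the number of vertices.

Suppose that there is one vertex. Let $H\subseteq GL(V)$ be the connected group of elements that fix $I$ pointwise. It acts on $Y$. For each $d$ with $F_d\cap I\neq F_{d-1}\cap I$, choose $b_d\in (F_d\cap I)\setminus F_{d-1}$. These vectors form a basis of $I$. For any $G\in Y$ they can be completed to a basis $b_1,\ldots,b_n$ of $V$ with $G_d=\spn(b_1,\ldots,b_d)$ for all $d$. Hence $Y$ is a single $H$-orbit. It is therefore irreducible, and it maps onto $\Fl(V/I)$ because $H$ maps onto $GL(V/I)$.

Now let $y$ be a leaf, joined to $x$ by an edge with label $i$. Let $Y'$ be the corresponding variety for the tree with $y$ removed. If $i=0$, then $Y\cong Y'$ and there is nothing to prove. Assume $i\geq1$, and set
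$$
A=F^x_{i-1}\cap I,\qquad C=F^y_i\cap I,\qquad B=F^x_{i+1}\cap I.
$$
Then $A\subseteq C\subseteq B$, and each inclusion has codimension at most one. On $Y'$ we have the rank two bundle $E=G^x_{i+1}/G^x_{i-1}$, which contains the constant bundle $B/A$ as a subbundle. Extending a point of $Y'$ to the vertex $y$ amounts to choosing a line $L=G^y_i/G^x_{i-1}$ in $E$. The extension lies in $Y$ exactly when $L\cap(B/A)=C/A$. There are three cases.
\begin{enumerate}
\item If $C\neq A$, then $L$ must be $C/A$, and $Y\cong Y'$.
\item If $C=A\neq B$, then $L$ is any line other than $B/A$, and $Y$ is the complement of a section in $\mathbb P(E)$.
\item If $A=B$, then $L$ is arbitrary, and $Y=\mathbb P(E)$.
\end{enumerate}
In each case $Y$ is irreducible and maps onto $Y'$.

It remains to compare the flags that $G^x$ and $G^y$ induce on $V/I$. We have
$$
(G^x_{i+1}+I)/(G^x_{i-1}+I)\cong E/(B/A).
$$
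In cases (1) and (2) this space has dimension at most one. The two induced flags are then equal, as the label $0$ in $\Gamma/\tau$ requires. In case (3) this space is $E$ itself. As $L$ varies, the flag induced by $G^y$ then runs over all flags that agree with the one induced by $G^x$ outside dimension $i-\tau(x,i)$. Together with the induction hypothesis, this shows that the image of $Y$ is $Z_{\Gamma/\tau}(V/I)$.
\end{proof}

\section{Rank of a generic projection}\label{sec:rank}
Fix an integer $q\geq0$. A {\it marking} of $\Gamma$ is a list $(x_1,d_1),\ldots,(x_N,d_N)$, where each $x_j$ is a vertex and $0\leq d_j\leq n$. Repetitions are allowed. For $F\in Z_\Gamma(V)$ we write $U_j=U_j(F)=F^{x_j}_{d_j}$.

Let $\Mat(q,N)$ be the space of $q\times N$ matrices. A matrix $z\in\Mat(q,N)$ gives a linear map $V^N\to V^q$. We study its restriction
$$
\Phi_{F,z}:U_1\oplus\cdots\oplus U_N\longrightarrow V^q,\qquad
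(v_1,\ldots,v_N)\longmapsto\Big(\sum_{j}z_{cj}v_j\Big)_{1\leq c\leq q}.
$$
The {\it corank} of a linear map is the dimension of its cokernel. The corank of $\Phi_{F,z}$ is an upper semicontinuous function of $(F,z)$.

If $(F,I)$ has type $\tau$, we give $\Gamma/\tau$ the marking $(x_j,d_j-\tau(x_j,d_j))$. Then $U_j(F/I)=(U_j+I)/I$, and the cokernel of $\Phi_{F/I,z}$ is $V^q/(\im\Phi_{F,z}+I^q)$. Hence
\begin{equation}\label{eq:easy}
\cork\Phi_{F,z}\ \geq\ \cork\Phi_{F/I,z}\ \geq\ \delta_F(I),
\end{equation}
where
$$
\delta_F(I):=q\dim(V/I)-\sum_{j=1}^N\dim\big((U_j+I)/I\big).
$$

We need a standard property of a matrix of maximal rank in a linear space of matrices, which goes back to Flanders \cite{Fla}.

\begin{lemma}\label{lem:max}
Fix $F$, and suppose that $z$ minimizes the corank of $\Phi_{F,z}$. Let $v=(v_1,\ldots,v_N)\in\ker\Phi_{F,z}$ and $I=\spn(v_1,\ldots,v_N)$. Then
$$
\cork\Phi_{F/I,z}=\cork\Phi_{F,z}.
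$$
\end{lemma}
\begin{proof}
We drop $F$ from the notation. Choose $u_1,\ldots,u_\rho$ whose images form a basis of $\im\Phi_z$. Let $z'$ be any matrix. For $t\neq0$, the image of $\Phi_{z+tz'}=\Phi_z+t\Phi_{z'}$ contains the $\rho+1$ vectors
$$
\Phi_{z'}(v)\qquad\text{and}\qquad\Phi_z(u_a)+t\,\Phi_{z'}(u_a)\quad(1\leq a\leq\rho).
$$
By the choice of $z$ they are linearly dependent for all $t\neq0$, and hence also for $t=0$. So $\Phi_{z'}(v)\in\im\Phi_z$. Taking for $z'$ the matrices with one nonzero entry, we obtain $I^q\subseteq\im\Phi_z$.
\end{proof}

\begin{theorem}\label{thm:rank}
Let $e$ be the minimum of $\cork\Phi_{F,z}$ over $Z_\Gamma(V)\times\Mat(q,N)$. Then for every $F\in Z_\Gamma(V)$ there is a subspace $J\subseteq V$ with $\delta_F(J)\geq e$. Consequently, for generic $(F,z)$,
$$
\cork\Phi_{F,z}=\max_{J\subseteq V}\delta_F(J).
$$
\end{theorem}
\begin{proof}
The second statement follows from the first and \eqref{eq:easy}. We prove the first by induction on $n$, for all labeled trees and markings at once. If some $\Phi_{F,z}$ is injective, then $e=qn-\sum_jd_j$ and we may take $J=0$. This includes the case $n=0$. So assume that no $\Phi_{F,z}$ is injective.

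Let $\Omega\subseteq Z_\Gamma(V)\times\Mat(q,N)$ be the dense open set on which the corank is $e$. For a type $\tau$, let $\Omega_\tau$ be the set of $(F,z)\in\Omega$ for which there is a nonzero $v\in\ker\Phi_{F,z}$ such that $(F,\spn(v_1,\ldots,v_N))$ has type $\tau$. These finitely many sets cover the irreducible variety $\Omega$, so we can fix $\tau$ with $\Omega_\tau$ dense. The subspaces of type $\tau$ have some dimension $r\geq1$.

Let $e'$ be the minimal corank for the tree $\Gamma/\tau$, with the marking defined above, in dimension $n-r$. We claim that
\begin{equation}\label{eq:claim}
e'\geq e.
\end{equation}
Consider the closed set
$$
S=\{z\in\Mat(q,N)\mid\cork\Phi_{F',z}\geq e\text{ for all }F'\in Z_{\Gamma/\tau}(\C^{n-r})\}.
$$
We must show that $S=\Mat(q,N)$. Since $\Omega_\tau$ has dense image in $\Mat(q,N)$, it suffices to show that $z\in S$ whenever $(F,z)\in\Omega_\tau$.

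Fix such a pair, together with a kernel element $v$ whose span $I$ has type $\tau$. Let $Y$ be the variety of Lemma \ref{lem:lift}. For $G\in Y$ we have
$$
v_j\in U_j(F)\cap I=U_j(G)\cap I\qquad\text{for all }j,
$$
so the same tuple $v$ lies in the kernel of $\Phi_{G,z}$. The set $Y^\circ=\{G\in Y\mid(G,z)\in\Omega\}$ is open in $Y$ and contains $F$. It is dense because $Y$ is irreducible. For $G\in Y^\circ$, Lemma \ref{lem:max} gives
$$
\cork\Phi_{G/I,z}=\cork\Phi_{G,z}=e.
$$
By Lemma \ref{lem:lift}, the points $G/I$ with $G\in Y^\circ$ are dense in $Z_{\Gamma/\tau}(V/I)$. Semicontinuity now gives $\cork\Phi_{F',z}\geq e$ for every $F'\in Z_{\Gamma/\tau}(V/I)$. Thus $z\in S$, and \eqref{eq:claim} is proved.

Let $(F,z)\in\Omega_\tau$ and $I$ be as before. The induction hypothesis, applied to the point $F/I$, gives a subspace $J$ with $I\subseteq J\subseteq V$ and
$$
\delta_F(J)=\delta_{F/I}(J/I)\geq e'\geq e.
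$$
So the required subspace exists for all $F$ in a dense subset of $Z_\Gamma(V)$. On the other hand, for each $s$ the condition $\delta_F(J)\geq e$ is closed in $Z_\Gamma(V)\times\Gr(s,V)$. Grassmannians are projective, so the set of $F$ for which such a $J$ exists is closed. It is therefore all of $Z_\Gamma(V)$.
\end{proof}

\section{Saturation for trees of flags}\label{sec:main}
\subsection{The modules}
From now on $V=\C^n$ with $n\geq1$. A {\it dominant weight} is a weakly decreasing vector $\lambda\in\Z^n$, and $|\lambda|$ is the sum of its entries. We write $\omega_d=(1^d,0^{n-d})$. For a flag $F$, let $\ell_\lambda(F)\subseteq V_\lambda$ be the unique line preserved by the stabilizer of $F$. For example, $\ell_{\omega_d}(F)$ is the line $\det F_d$ in $\bigwedge^dV$.

\begin{definition}
Let $\bl=(\lambda^x)$ assign a dominant weight to each vertex of a labeled tree $\Gamma$. We define the $GL(V)$-module
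$$
M_\Gamma(\bl)=\sum_{F\in Z_\Gamma(V)}\ \bigotimes_x\ell_{\lambda^x}(F^x)\ \subseteq\ \bigotimes_xV_{\lambda^x}.
$$
\end{definition}

Every dominant weight is a sum of weights from $\omega_1,\ldots,\omega_n,-\omega_n$. Choose such an expression for each $\lambda^x$. Record each summand $\omega_d$ of $\lambda^x$ as a pair $(x,d)$, and let $q$ be the total number of summands $-\omega_n$. This gives a marking of $\Gamma$. The Cartan embedding $V_{\lambda+\mu}\subseteq V_\lambda\otimes V_\mu$ takes $\ell_{\lambda+\mu}(F)$ to $\ell_\lambda(F)\otimes\ell_\mu(F)$. Therefore
\begin{equation}\label{eq:model}
M_\Gamma(\bl)\cong\sum_{F\in Z_\Gamma(V)}D(F),\qquad\text{where}\quad D(F)=\bigotimes_{j=1}^N\det U_j(F)\otimes(\det V)^{-q}.
\end{equation}
Here the sum is taken inside $\bigotimes_j\bigwedge^{d_j}V\otimes(\det V)^{-q}$.

\subsection{Invariants}
Call a type $\tau$ {\it generic} if the set of $F\in Z_\Gamma(V)$ that admit a subspace $I$ with $(F,I)$ of type $\tau$ is dense. This notion depends only on $\Gamma$ and $n$. Put
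$$
|\bl|=\sum_x|\lambda^x|,\qquad
\langle\bl,\tau\rangle=\sum_x\sum_{d=1}^n\lambda^x_d\,\big(\tau(x,d)-\tau(x,d-1)\big).
$$
Both expressions are linear in $\bl$. In terms of the marking, if $(F,I)$ has type $\tau$, then
\begin{equation}\label{eq:pairing}
|\bl|=\sum_jd_j-qn,\qquad\langle\bl,\tau\rangle=\sum_j\dim(U_j\cap I)-q\dim I.
\end{equation}

\begin{proposition}\label{prop:inv}
The module $M_\Gamma(\bl)$ contains the trivial representation if and only if $|\bl|=0$ and $\langle\bl,\tau\rangle\leq0$ for every generic type $\tau$.
\end{proposition}
\begin{proof}
By complete reducibility, $M_\Gamma(\bl)$ contains the trivial representation if and only if it carries a nonzero invariant linear form. We use the model \eqref{eq:model}.

Let $\theta$ be such a form. The action of the scalars shows that $|\bl|=0$. The inequalities follow from the usual one-parameter subgroup argument. The set of $F$ with $\theta(D(F))\neq0$ is open and nonempty. So, given a generic type $\tau$, we can find $(F,I)$ of type $\tau$ and $u\in D(F)$ with $\theta(u)\neq0$. Let $g_t$ act by the scalar $t$ on $I$ and trivially on a complement of $I$. Choose for each $U_j$ a basis that extends a basis of $U_j\cap I$. Then \eqref{eq:pairing} shows that $t^{-\langle\bl,\tau\rangle}g_tu$ is a polynomial in $t$. If $\langle\bl,\tau\rangle>0$, then $\theta(u)=\theta(g_tu)$ tends to $0$ with $t$, a contradiction.

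Conversely, assume that the conditions hold. There are finitely many types, so we can choose $F\in Z_\Gamma(V)$ such that $(F,J)$ has generic type for every subspace $J$. If this type is $\tau$, then \eqref{eq:pairing} and $|\bl|=0$ give
$$
\delta_F(J)=q(n-\dim J)-\sum_j\big(d_j-\dim(U_j\cap J)\big)=\langle\bl,\tau\rangle\leq0.
$$
By Theorem \ref{thm:rank} we have $e=0$. So some $\Phi_{G,z}$ is surjective, and it is bijective because $\sum_jd_j=qn$.

As in \cite{DW,Bel}, the invariant is now a determinant. Define $\iota_j:V\to V^q$ by $\iota_j(v)=(z_{1j}v,\ldots,z_{qj}v)$. The map
$$
\bigotimes_j\textstyle\bigwedge^{d_j}V\longrightarrow\bigwedge^{qn}(V^q)\cong(\det V)^q,\qquad
\alpha_1\otimes\cdots\otimes\alpha_N\longmapsto\iota_1(\alpha_1)\wedge\cdots\wedge\iota_N(\alpha_N),
$$
is $GL(V)$-equivariant. Tensoring with $(\det V)^{-q}$ gives an invariant linear form. Its restriction to $D(G)$ is the determinant of $\Phi_{G,z}$, which is nonzero.
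\end{proof}

\subsection{The cone of highest weights}
Form a labeled tree $\Gamma^+$ by attaching to one vertex of $\Gamma$ a path whose labels spell a reduced word of $w_0$. Let $y$ be the far end of the path. (We assume $n\geq2$, since everything below is trivial for $n=1$.) Given $\bl$ and a dominant weight $\nu$, extend $\bl$ to $\Gamma^+$ by placing $(-\nu_n,\ldots,-\nu_1)$ at $y$ and $0$ at the other new vertices. Call the result $(\bl,\nu)^+$.

\begin{theorem}\label{thm:main}
The representation $V_\nu$ occurs in $M_\Gamma(\bl)$ if and only if $|\nu|=|\bl|$ and
$$
\langle(\bl,\nu)^+,\tau\rangle\leq0\qquad\text{for every generic type $\tau$ of $\Gamma^+$.}
$$
Hence the pairs $(\bl,\nu)$ for which $V_\nu$ occurs in $M_\Gamma(\bl)$ are the lattice points of a rational polyhedral cone.
\end{theorem}
\begin{proof}
The Bott--Samelson variety of a reduced word of $w_0$ maps onto $\Fl(V)$. So $Z_{\Gamma^+}(V)$ maps onto $Z_\Gamma(V)\times\Fl(V)$, where the second factor records $F^y$. It follows that
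$$
M_{\Gamma^+}\big((\bl,\nu)^+\big)\cong M_\Gamma(\bl)\otimes V_\nu^*.
$$
Now apply Proposition \ref{prop:inv}. The resulting conditions, together with dominance, form a finite system of homogeneous linear equations and inequalities with integer coefficients.
\end{proof}

\section{Kostant--Kumar modules and Stanley symmetric functions}\label{sec:app}
\subsection{Reduced paths}
Let $e_1,\ldots,e_n$ be the standard basis of $V$. For $C\subseteq\{1,\ldots,n\}$, let $e_C$ be the wedge product of the $e_i$ with $i\in C$. For $\sigma\in S_n$, let $E^\sigma$ be the flag with $E^\sigma_d=\spn(e_{\sigma(1)},\ldots,e_{\sigma(d)})$.

A {\it reduced path} is a sequence of permutations $\sigma_0={\rm id},\sigma_1,\ldots,\sigma_L$ such that $\sigma_t=\sigma_{t-1}s_{i_t}$ for a simple transposition $s_{i_t}$, and $\sigma_t$ has length $t$. It determines a labeled tree $\Gamma$, namely the path with vertices $0,1,\ldots,L$ and labels $i_1,\ldots,i_L$.

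\begin{lemma}\label{lem:cyclic}
For a reduced path, the $GL(V)$-module $M_\Gamma(\bl)$ is generated by the single line $\bigotimes_t\ell_{\lambda^t}(E^{\sigma_t})$.
\end{lemma}
\begin{proof}
The tuple $(E^{\sigma_t})_t$ is a point of $Z_\Gamma(V)$. Its orbit maps onto the orbit of the pair $(E^{\sigma_0},E^{\sigma_L})$, which has dimension $\dim\Fl(V)+L$ by the Bruhat decomposition. This is the dimension of the irreducible variety $Z_\Gamma(V)$, so the orbit of the tuple is dense. A dense subset of $Z_\Gamma(V)$ suffices to span $M_\Gamma(\bl)$.
\end{proof}

\subsection{Refined Littlewood--Richardson coefficients}
\begin{proof}[Proof of Theorem \ref{thm:intro}(2)]
If $w={\rm id}$, then $K(\lambda,w,\mu)=V_{\lambda+\mu}$ and the statement is clear. Otherwise choose a reduced path with $\sigma_L=w$. Put $\lambda^0=\lambda$, $\lambda^L=\mu$, and $\lambda^t=0$ for $0<t<L$. The lines $\ell_\lambda(E^{\rm id})$ and $\ell_\mu(E^w)$ are spanned by $v_\lambda$ and $v_{w\mu}$. So $M_\Gamma(\bl)=K(\lambda,w,\mu)$ by Lemma \ref{lem:cyclic}, and Theorem \ref{thm:main} applies.
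\end{proof}

\subsection{Edelman--Greene coefficients}
Let $\mathfrak S_w$ be the Schubert polynomial of $w\in S_n$. Let $1^m\times w\in S_{m+n}$ be the permutation that fixes $1,\ldots,m$ and sends $m+i$ to $m+w(i)$. We use the convention for Stanley symmetric functions in which
\begin{equation}\label{eq:stable}
F_w(x_1,\ldots,x_m)=\mathfrak S_{1^m\times w}(x_1,\ldots,x_m,0,\ldots,0)
\end{equation}
for all $m$; see \cite{BJS}. The other common convention replaces $w$ by $w^{-1}$, which does not affect Theorem \ref{thm:intro}. Put
$$
C_p=\{i<p\mid w(i)>w(p)\},\qquad u_w=e_{C_1}\otimes\cdots\otimes e_{C_n}.
$$

\begin{theorem}[\cite{KP}]\label{thm:KP}
The span of the orbit of $u_w$ under the invertible upper triangular matrices has character $\mathfrak S_w$.
\end{theorem}

The following consequence is well known (see \cite{Mag,RS}). We include the short deduction.

\begin{corollary}\label{cor:KP}
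We have $a_{w,\nu}\neq0$ if and only if $\nu$ has at most $n$ parts and $V_\nu$ occurs in the $GL(n)$-module generated by $u_w$.
\end{corollary}
\begin{proof}
Let $m\geq n$. The tensor $u_{1^m\times w}$ is a copy of $u_w$ placed on the last $n$ coordinates of $\C^{m+n}$. Setting the last $n$ variables to zero in a character corresponds to applying the coordinate projection $\pi:\C^{m+n}\to\C^m$ to the module. As $b$ runs over the invertible upper triangular matrices, the restriction of $\pi b$ to the last $n$ coordinates runs over all linear maps $\C^n\to\C^m$. The injective maps are dense among these. So by \eqref{eq:stable} and Theorem \ref{thm:KP}, the $GL(m)$-module generated by $u_w$ has character $F_w(x_1,\ldots,x_m)$.

Regard $u_w$ as an element of $(\C^n)^{\otimes k}\subseteq(\C^m)^{\otimes k}$, where $k$ is the length of $w$. By Schur--Weyl duality, the highest weight $\nu$ occurs in the module generated by $u_w$ if and only if $u_w$ has a nonzero $\nu$-isotypic component under $S_k$. This condition does not depend on $m\geq n$.
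\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}(1)]
We place the sets $C_p$ on a reduced path, as in \cite{Mag}. For $1\leq p\leq n$, let $\rho_p$ be the permutation whose one-line notation lists $1,\ldots,p$ in decreasing order of their values under $w$, followed by $p+1,\ldots,n$. Then $\rho_1={\rm id}$. We obtain $\rho_p$ from $\rho_{p-1}$ by moving the letter $p$ to the left, one place at a time, past smaller letters. Each move raises the length by one, so all the $\rho_p$ lie on one reduced path.

The letters that precede $p$ in $\rho_p$ are exactly those of $C_p$. Hence $e_{C_p}$ spans the line $\ell_{\omega_d}(E^{\rho_p})$, where $d=|C_p|$ and $\omega_0=0$. Define $\bl$ by adding, for each $p$, the weight $\omega_{|C_p|}$ at the vertex corresponding to $\rho_p$. By Lemma \ref{lem:cyclic} and the Cartan embeddings, $M_\Gamma(\bl)$ is isomorphic to the module generated by $u_w$. Corollary \ref{cor:KP} and Theorem \ref{thm:main} now identify the Schur support of $F_w$ with the set of lattice points $\nu$ in a convex polyhedron.
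\end{proof}

\begin{remark}
The involution $s_\nu\mapsto s_{\nu'}$ sends $F_w$ to $F_{w^{-1}}$. So the conjugates of the partitions in the Schur support of $F_w$ also form the set of lattice points of a polytope.
\end{remark}

\subsection{Other diagrams and Demazure characters}
Two sets of integers $C$ and $C'$ are {\it strongly separated} if every element of $C\setminus C'$ is less than every element of $C'\setminus C$, or the other way round. Leclerc and Zelevinsky \cite{LZ} showed that for any family of pairwise strongly separated subsets of $\{1,\ldots,n\}$, there is a reduced path such that each member has the form $\{\sigma_t(1),\ldots,\sigma_t(d)\}$. Lemma \ref{lem:cyclic} and Theorem \ref{thm:main} then give the following.

\begin{corollary}
Let $C_1,\ldots,C_N\subseteq\{1,\ldots,n\}$ be pairwise strongly separated. The tuples $(m_1,\ldots,m_N,\nu)$ with $m_j\geq0$ for which $V_\nu$ occurs in the $GL(n)$-module generated by $\bigotimes_je_{C_j}^{\otimes m_j}$ are the lattice points of a rational polyhedral cone.
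\end{corollary}

These modules are the Schur modules of the percentage-avoiding diagrams of Reiner and Shimozono \cite{RS}.

Theorem \ref{thm:main} applies to words that are not reduced as well. Let
$$
\pi_if=\frac{x_if-x_{i+1}s_i(f)}{x_i-x_{i+1}}
$$
be the Demazure operator, and let $\pi_{w_0}$ be the product of these operators along a reduced word of $w_0$. For any word $i_1,\ldots,i_L$ and integers $m_t\geq0$, put
$$
\chi_m=\pi_{i_1}\Big(x^{m_1\omega_{i_1}}\,\pi_{i_2}\big(x^{m_2\omega_{i_2}}\cdots\pi_{i_L}(x^{m_L\omega_{i_L}})\cdots\big)\Big).
$$
Let $\Gamma$ be the path with vertices $0,\ldots,L$ and labels $i_1,\ldots,i_L$. By Lakshmibai, Littelmann and Magyar \cite{LLM}, $\chi_m$ is the character of the {\it generalized Demazure module}, which is the span of the lines $\bigotimes_{t\geq1}\ell_{m_t\omega_{i_t}}(F^t)$ over all $F\in Z_\Gamma(V)$ with $F^0=E^{\rm id}$. Prefixing a reduced word of $w_0$, with multiplicities zero, removes the condition on $F^0$. So $\pi_{w_0}\chi_m$ is the character of $M_\Gamma(\bl)$, where $\lambda^0=0$ and $\lambda^t=m_t\omega_{i_t}$.

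\begin{corollary}
For every word $i_1,\ldots,i_L$, the pairs $(m,\nu)$ for which $s_\nu(x_1,\ldots,x_n)$ occurs in $\pi_{w_0}\chi_m$ are the lattice points of a rational polyhedral cone.
\end{corollary}

\section{Further questions}\label{sec:other}
\subsection{Classes of other subvarieties}
Stanley symmetric functions are among the cohomology classes of positroid varieties in Grassmannians \cite{KLS}. One might hope that Theorem \ref{thm:intro}(1) holds for the class of every irreducible subvariety. It does not.

\begin{example}
Identify the big cell of $\Gr(4,8)$ with the space of $4\times4$ matrices. Let $X$ be the closure of the $8$-dimensional linear space
$$
T=\left\{\begin{pmatrix}P&A\\A^{\mathsf T}&0\end{pmatrix}\ \middle|\ P,A\in\Mat(2,2)\right\}.
$$
The conormal spaces at a given point to the translates of the Schubert cell of class $s_\nu$ through that point are spanned by the forms
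$$
M\longmapsto f_i^{\mathsf T}Mg_c,\qquad(i,c)\in\nu,
$$
where $f_1,\ldots,f_4$ and $g_1,\ldots,g_4$ are arbitrary bases of $\C^4$. Let $|\nu|=8$. By Kleiman's transversality theorem \cite{Kle}, $\int_Xs_\nu\neq0$ if and only if these forms are independent on $T$ for some pair of bases, or equivalently for a generic pair. The standard bases show that this holds for $\nu=(4,4,0,0)$ and for $\nu=(2,2,2,2)$.

Consider the midpoint $\nu=(3,3,1,1)$. Write $f_i=(f_i',f_i'')$ and $g_c=(g_c',g_c'')$ in $\C^2\oplus\C^2$. Adding multiples of earlier basis vectors to later ones does not change the span of the forms. So for generic bases we may assume that $f_3'=f_4'=g_3'=0$. The boxes $(1,3)$ and $(2,3)$ then give the forms $a^{\mathsf T}Ag_3''$ with $a\in\C^2$. The boxes $(3,1)$ and $(4,1)$ give the forms $(g_1')^{\mathsf T}Ab$ with $b\in\C^2$. These two spaces share the nonzero form $(g_1')^{\mathsf T}Ag_3''$. Thus $\int_Xs_{(3,3,1,1)}=0$. Passing to complementary partitions, we see that the Schur support of $[X]$ is not convex.
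\end{example}

Positroid varieties are governed by cyclic families of flags, and Lemma \ref{lem:lift} uses the absence of cycles. Our method therefore does not answer the next question.

\begin{problem}
Is the Schur support of the class of every positroid variety the set of lattice points of a polytope?
\end{problem}

\subsection{A recursion for the inequalities}
The inequalities of Theorem \ref{thm:main} are indexed by a finite set that is defined geometrically. For three independent flags, Horn's recursion describes a sufficient set of inequalities in terms of the same problem in smaller dimension \cite{Kly,KT,Bel}. We have not obtained such a recursion for general trees.

\begin{problem}
Describe the generic types of a labeled tree recursively, and determine which of them give facets of the cone in Theorem \ref{thm:main}.
\end{problem}

\end{document}
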